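\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\g}{\Gamma}
\newcommand{\cross}[1]{C(#1) \rtimes_r \Gamma}
\newcommand{\Cst}{\mathrm{C}^{\ast}}
\newcommand{\Cstr}{\mathrm{C}_r^{\ast}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\IN}{{\mathbb N}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\bX}{\tilde{X}}
\newcommand{\bW}{\tilde{W}}
\title[$\Cst$-simple stabilizer subgroups and the ideal structure]{$\Cst$-simple stabilizer subgroups and the ideal structure of reduced crossed products}
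\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that the intersection property of a topological dynamical system is decided by its stabilizer subgroups, regarded as abstract groups.
For a countable group $\Gamma$ acting on an arbitrary compact Hausdorff space $X$, every non-zero ideal of $C(X)\rtimes_r\Gamma$ meets $C(X)$ if and only if the points with $\mathrm{C}^*$-simple stabilizer are dense.
This sharpens Kawabe's characterization and removes minimality from a theorem of Bray--Kennedy and Boldrini.
For uncountable groups the statement is false, and we prove a local form of it which holds for all discrete groups.
For countable groups we also compute the stabilizers of the equivariant injective envelope over a generic point, and obtain an explicit ideal which is maximal among those having zero intersection with $C(X)$.
\end{abstract}
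\maketitle

\section{Introduction}
Let $\g$ be a discrete group. It is assumed to be countable only where this is stated.
By a \emph{compact $\g$-space} we mean a compact Hausdorff space on which $\g$ acts by homeomorphisms, and $\g_x$ is the stabilizer of a point $x$.
Ideals are closed and two-sided.
A group $H$ is \emph{$\Cst$-simple} if $\Cstr H$ is simple, so the trivial group is $\Cst$-simple.

\begin{defn}
Let $X$ be a compact $\g$-space and $B$ a $\Cst$-algebra containing $C(X)$.
Then $C(X)$ \emph{detects the ideals} of $B$ if $J\cap C(X)\neq0$ for all non-zero ideals $J$ of $B$.
If this holds for $B=\cross{X}$, then $X$ has the \emph{intersection property}.
\end{defn}

By Sierakowski's theorem \cite[Theorem 1.10]{sierakowski}, all ideals of $\cross{X}$ come from invariant ideals of $C(X)$ exactly when the action is exact and all closed invariant subsets of $X$ have the intersection property.
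Extending the work of Kawamura--Tomiyama \cite{kt} and Kennedy \cite{kennedy}, Kawabe expressed the latter condition in terms of the Chabauty space $\Sub(\g)$ of subgroups of $\g$.

\begin{thm}[Kawabe, {\cite[Theorem 1.6]{kawabe}}]\label{thmkaw}
For countable $\g$ and a compact $\g$-space $X$, the following are equivalent.
\begin{enumerate}
\item All closed invariant subsets of $X$ have the intersection property.
\item Whenever $x\in X$ and $\Lambda\le\g_x$ is amenable, some net $(g_i)$ in $\g$ satisfies $g_ix\to x$ and $g_i\Lambda g_i^{-1}\to\{e\}$.
\end{enumerate}
\end{thm}

Criteria of this type were later obtained for noncommutative coefficients, under a cohomological hypothesis, by Kennedy--Schafhauser \cite{ks}, and for \'etale groupoids by Kennedy--Kim--Li--Raum--Ursu \cite{kklru}.
Condition (ii) depends on the position of $\g_x$ in $\g$ and on the return times of $x$.
Ozawa \cite[Theorem 14]{ozawa} proved that a minimal action with one $\Cst$-simple stabilizer has a simple crossed product, and asked about the converse.
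After a partial answer by Hartman--Kalantar \cite{hk}, the question was settled recently.

\begin{thm}[Bray--Kennedy \cite{bk}, Boldrini \cite{boldrini}]\label{thmbk}
Let $\g$ be countable and $X$ a minimal compact $\g$-space.
Then $\cross{X}$ is simple if and only if $\g_x$ is $\Cst$-simple for some $x$, and in that case such points form a comeager set.
\end{thm}

Boldrini also proves the version with a comeager set for minimal second countable Hausdorff \'etale groupoids with compact unit space.
Both proofs use minimality to spread an obstruction from one open set over the whole space.
Our first main result removes this hypothesis.

\begin{thm}\label{thmA}
For countable $\g$ and any compact $\g$-space $X$, the following are equivalent.
\begin{enumerate}
\item The intersection property holds for $X$.
\item The set $\{x\in X:\g_x\text{ is $\Cst$-simple}\}$ is dense.
\item This set is comeager.
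\end{enumerate}
\end{thm}

That (ii) implies (i) is \cite[Lemma 2.4]{kawabe}; the converse is the new part.
It leads to a form of Theorem \ref{thmkaw} in which neither amenable subgroups nor return times appear.

\begin{thm}\label{thmB}
For countable $\g$ and any compact $\g$-space $X$, the following are equivalent.
\begin{enumerate}
\item All closed invariant subsets of $X$ have the intersection property.
\item The points with $\Cst$-simple stabilizer are dense in each orbit closure.
\end{enumerate}
If $X$ is metrizable, these are also equivalent to the next condition.
\begin{enumerate}\setcounter{enumi}{2}
\item For each $x\in X$ there is $x'\in X$ such that $\overline{\g x'}=\overline{\g x}$ and $\g_{x'}$ is $\Cst$-simple.
\end{enumerate}
\end{thm}

Thus, for an exact action of a countable group on a compact metrizable space, (iii) is necessary and sufficient for all ideals of $\cross{X}$ to come from $C(X)$.

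One would like to drop the countability and metrizability assumptions, but neither can be dropped.
Theorem \ref{thmbk} fails for uncountable groups \cite{bk}.
The action used there is topologically free, so that example disappears if $\g_x$ is replaced by the group $\g_x^\circ$ of elements acting trivially near $x$.
Example \ref{exunc} shows that Theorem \ref{thmA} fails even after this replacement, and Example \ref{exmet} shows that Theorem \ref{thmB} (iii) needs metrizability.
What survives in full generality is a local statement.

\begin{defn}
Let $H\le\g$. A finite set $F\subset\g\setminus\{e\}$ is \emph{confining for $H$} if there is an amenable subgroup $\Lambda\le H$ with $s\Lambda s^{-1}\cap F\ne\emptyset$ for all $s\in H$.
\end{defn}

By \cite[Theorem 1.1]{kennedy}, $H$ is $\Cst$-simple if and only if it has no confining set.
We write $\g_{(U)}$ for the group of elements fixing a set $U\subset X$ pointwise, and $D_X$ for the commutant of $C(X)$ in $\cross{X}$.

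\begin{thm}\label{thmC}
For any discrete group $\g$ and any compact $\g$-space $X$, the following are equivalent.
\begin{enumerate}
\item The intersection property holds for $X$.
\item $C(X)$ detects the ideals of $D_X$.
\item $C(X)$ detects the ideals of every $\Cst$-algebra $B$ with $D_X\subset B\subset\cross{X}$.
\item For each finite $F\subset\g\setminus\{e\}$, the set
\[
W_F=\{x\in X: F\text{ is confining for }\g_x\}
\]
has empty interior.
\item For each non-empty open $U\subset X$ and each finite $F\subset\g_{(U)}\setminus\{e\}$, there is a non-empty open $V\subset U$ such that $F$ is not confining for $\g_{(V)}$.
\end{enumerate}
\end{thm}

The ideals in (ii) are not required to be $\g$-invariant, and the conjugating elements in (v) do not move any point of $V$.

Our second main result applies whether or not $X$ has the intersection property.
Let $C(\bX)$ be the $\g$-injective envelope of $C(X)$ and $q\colon\bX\to X$ the factor map.
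The stabilizers of $\bX$ are the obstruction to the intersection property \cite[Theorem 3.4]{kawabe}, and we compute them from those of $X$.
For a group $H$, let $\cA(H)$ be the set of stabilizers of points of its Furstenberg boundary.
This is the \emph{Furstenberg URS} (uniformly recurrent subgroup) of $H$, studied by Le Boudec--Matte Bon \cite{lm}.

\begin{thm}\label{thmD}
Let $\g$ be countable and $X$ a compact $\g$-space. The set $X_{\mathrm{gen}}$ of points $x\in X$ satisfying
\[
\{\g_y: y\in q^{-1}(x)\}=\cA(\g_x)
\]
is comeager.
\end{thm}

For minimal $X$, Theorem \ref{thmbk} says when the two sides are generically trivial, whereas Theorem \ref{thmD} identifies them.
This gives a formula for the amenable URS of \cite[Theorem 1.8]{kawabe} in the minimal case.
For general $X$ it gives an explicit ideal of $\cross{X}$ which is maximal among those having zero intersection with $C(X)$.

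Sections \ref{pre} and \ref{inj} fix notation and collect what we need about injective envelopes.
Section \ref{conf} contains the key step, a formula for the interior of $W_F$.
The sets $W_F$, and the idea of using the canonical nature of $\cA(H)$ to produce invariant families of amenable subgroups, are taken from \cite{bk,boldrini}.
Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are proved in Section \ref{main}, and Theorem \ref{thmD} in Section \ref{fib}.
The ideal is constructed in Section \ref{maxid}, and the examples are given in Section \ref{exs}.

\section{Preliminaries}\label{pre}
Let $X$ be a compact $\g$-space.
The canonical unitaries of $\cross{X}$ are denoted by $\lambda_t$, and $E\colon\cross{X}\to C(X)$ is the canonical conditional expectation, which is faithful and equivariant.
The algebra $D_X$ is invariant under conjugation by $\g$.
If $U$ is open, $t\in\g_{(U)}$ and $h\in C(X)$ vanishes outside $U$, then
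\begin{equation}\label{eqcomm}
h\lambda_t=\lambda_th\in D_X .
\end{equation}

We give $\Sub(\g)\subset\{0,1\}^\g$ the product topology and the conjugation action.
The amenable subgroups form a closed subset, because a finitely generated subgroup of a limit is eventually contained in the members of the net.
Hence
\[
\cS_a(X,\g)=\{(x,\Lambda)\in X\times\Sub(\g):\Lambda\le\g_x,\ \Lambda\text{ amenable}\}
\]
is a compact $\g$-space.

Each $(x,\Lambda)\in\cS_a(X,\g)$ gives a representation $\pi_{x,\Lambda}$ of $\cross{X}$ on $\ell_2(\g/\Lambda)$,
\[
\pi_{x,\Lambda}(f\lambda_t)\delta_{g\Lambda}=f(tgx)\delta_{tg\Lambda}.
\]
It is the GNS representation of the state $f\lambda_t\mapsto f(x)1_\Lambda(t)$.
This state is obtained by compressing the regular representation at $x$ to $\ell_2(\Lambda)$ and applying the unit character of $\Cstr\Lambda$, so it is continuous for the reduced norm.
In particular, $1_\Lambda$ defines a state on $\Cstr\g$.

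For a finite set $F\subset\g$ we put
\[
O_F=\{x\in X:F\cap\g_x=F\cap\g_x^\circ\}=X\setminus\bigcup_{t\in F}\partial\,\Fix(t).
\]
This set is open and dense, and $x\mapsto F\cap\g_x$ is locally constant on it.

\section{Equivariant injective envelopes}\label{inj}
A \emph{$\g$-morphism} is an equivariant unital completely positive map.
Hamana's envelope $C(\bX)\supset C(X)$ has two defining properties \cite{hamana}.
It is \emph{injective}: a $\g$-morphism into $C(\bX)$ extends to any larger $\g$-operator system.
It is \emph{rigid}: a $\g$-morphism $C(\bX)\to C(\bX)$ fixing $C(X)$ pointwise is the identity.
The next proposition is \cite[Proposition 3.3]{kawabe}, whose proof makes no use of countability.

\begin{prop}\label{propenv}
The space $\bX$ has the following properties.
\begin{enumerate}
\item The fixed point set in $\bX$ of each $t\in\g$ is clopen. Thus $y\mapsto\g_y$ is continuous.
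\item All stabilizers $\g_y$, $y\in\bX$, are amenable.
\item An invariant subset of $\bX$ whose image in $X$ is dense is itself dense.
\end{enumerate}
\end{prop}

The following lemma is a version of \cite[Theorem 7.2 and Lemma 7.3]{kawabe} which keeps track of the base point.

\begin{lem}\label{lemdom}
Let $Y\subset\cS_a(X,\g)$ be a closed invariant set which projects onto $X$.
For each $y\in\bX$ there is $\Lambda\le\g_y$ with $(q(y),\Lambda)\in Y$.
\end{lem}
\begin{proof}
Let $M$ be the set of triples $(x,\Lambda,m)$, where $(x,\Lambda)\in Y$ and $m$ is a $\Lambda$-invariant Radon probability measure on $\bX$ with $q_*m=\delta_x$.
It is a compact $\g$-space.
An amenable subgroup of $\g_x$ preserves a probability measure on $q^{-1}(x)$, so $M$ projects onto $X$ and $C(X)\subset C(M)$.

The formula $\phi(f)(x,\Lambda,m)=m(f)$ defines a $\g$-morphism $\phi\colon C(\bX)\to C(M)$ which is the identity on $C(X)$.
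Injectivity gives a $\g$-morphism $\psi\colon C(M)\to C(\bX)$ which is also the identity on $C(X)$, and $\psi\circ\phi=\mathrm{id}$ by rigidity.
Take $(x,\Lambda,m)$ in the support of the measure $\mathrm{ev}_y\circ\psi$.
If $f\ge0$ and $f(y)=0$, then $\phi(f)\ge0$ has integral zero, whence $m(f)=0$.
Therefore $m=\delta_y$, which gives $x=q(y)$ and $\Lambda\le\g_y$.
\end{proof}

For a group $H$ acting on a point, the envelope is the Furstenberg boundary $\partial_FH$ \cite[Theorem 3.11]{kk}.
It is minimal and strongly proximal; in other words, the orbit closure of any probability measure on $\partial_FH$ contains all point masses.
By Proposition \ref{propenv}, $\cA(H)$ is a minimal closed $H$-invariant set of amenable subgroups of $H$.
It is preserved by isomorphisms of groups, so that
\begin{equation}\label{eqcan}
\cA(gHg^{-1})=g\cA(H)g^{-1}\qquad(H\le\g,\ g\in\g).
\end{equation}
We shall recognize $\cA(H)$ by its maximality, which is due to Le Boudec--Matte Bon \cite[\S2]{lm}.

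\begin{lem}\label{lemmin}
Let $\cY$ be a non-empty closed $H$-invariant set of amenable subgroups of $H$, each of which contains a member of $\cA(H)$.
Then $\cA(H)$ is contained in $\cY$ and is its only minimal closed invariant subset.
\end{lem}
\begin{proof}
Let $\cV\subset\cY$ be minimal.
The members of $\cA(H)$ lying in some member of $\cV$ form a non-empty closed invariant set, so they exhaust $\cA(H)$.
By Lemma \ref{lemdom} for the one-point space, some member of $\cV$ lies in a member of $\cA(H)$, and by minimality all of them do.
We can therefore build a chain $\Lambda_1\le K_1\le\Lambda_2\le K_2\le\cdots$ with $\Lambda_n\in\cA(H)$ and $K_n\in\cV$.
Its union belongs to both minimal sets, so they coincide.
\end{proof}

We write $\chi_t\in C(\bX)$ for the characteristic function of the fixed point set of $t$, and consider the representation
\[
\pi=\bigoplus_{y\in\bX}\pi_{y,\g_y}
\]
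of $\cross{\bX}\supset\cross{X}$.
It is faithful on $C(\bX)$, and $\g$ acts on its image by conjugation.
The next computation comes from the proof of \cite[Theorem 8.1]{kawabe}.

\begin{lem}\label{lemexp}
Let $\phi\colon\pi(\cross{\bX})\to C(\bX)$ be a $\g$-morphism such that $\phi\circ\pi$ is the identity on $C(X)$.
Then $\phi(\pi(f\lambda_t))=f\chi_t$ for all $f\in C(\bX)$ and $t\in\g$.
\end{lem}
\begin{proof}
By rigidity, $\Phi=\phi\circ\pi$ is the identity on $C(\bX)$, hence a $C(\bX)$-bimodule map.
If $t$ fixes $gy$, then $tg\g_y=g\g_y$.
Thus $\pi(\chi_t\lambda_t)=\pi(\chi_t)$, and so $\chi_t\Phi(\lambda_t)=\chi_t$.
If $ty\ne y$, choose $h\in C(\bX)$ with $h(y)=1$ and $h\lambda_th=0$.
Then $\Phi(\lambda_t)(y)=\Phi(h\lambda_th)(y)=0$.
Hence $\Phi(\lambda_t)=\chi_t$.
\end{proof}

\section{Confining sets and injective envelopes}\label{conf}
In this section $F$ is a finite subset of $\g\setminus\{e\}$.
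For $H\le\g$, let $P(H)$ be the set of finitely supported probability measures on $H$.
For $\mu\in P(H)$ and $t\in\g$, put
\[
\lambda_t^\mu=\sum_{s}\mu(s)\lambda_{s^{-1}ts}\in\Cstr\g .
\]
We first state the averaging theorem of Haagerup \cite{haagerup} and Kennedy \cite{kennedy} for one finite set at a time.
The norm estimate goes back to Powers \cite{powers}, and the equivalence of (i) and (ii) appears in \cite{bk,boldrini}.

\begin{lem}\label{lemconf}
For $H\le\g$, the following are equivalent.
\begin{enumerate}
\item $F$ is not confining for $H$.
\item Some member of $\cA(H)$ is disjoint from $F$.
\item For each $\varepsilon>0$ there is $\mu\in P(H)$ with $\sum_{t\in F\cap H}\|\lambda_t^\mu\|<\varepsilon$.
\item There is $\mu\in P(H)$ with $\sum_{t\in F\cap H}\|\lambda_t^\mu\|<1$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\cA(H)$ is a non-empty $H$-invariant set of amenable subgroups, (i) implies (ii).
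Clearly (iii) implies (iv).
If $F$ is confining for $H$ and $\Lambda$ is as in the definition, then $\sum_{t\in F\cap H}1_\Lambda(s^{-1}ts)\ge1$ for all $s\in H$.
As $1_\Lambda$ is a state, (iv) fails.

Assume (ii), and take $z\in\partial_FH$ with $H_z\cap F=\emptyset$.
Choose a neighborhood $U$ of $z$ such that $tU\cap U=\emptyset$ for $t\in F\cap H$.
We may take $U$ clopen, since $\partial_FH$ is Stonean \cite[Proposition 3.3]{kawabe}.
Let $p_s\in C(\partial_FH)$ be the characteristic function of the complement of $s^{-1}U$.

Given $\delta>0$, there is $\mu\in P(H)$ with $\sum_s\mu(s)p_s\le\delta$.
Otherwise the Hahn--Banach theorem would give a probability measure $m$ with $m(p_s)\ge\delta$ for all $s$, and $\delta_z$ would not lie in the closure of $Hm$.
For $t\in F\cap H$, the unitary $u_s=\lambda_{s^{-1}ts}$ satisfies $(1-p_s)u_s(1-p_s)=0$ in $C(\partial_FH)\rtimes_rH$.
Hence $u_s=p_su_s+(1-p_s)u_sp_s$, and the Cauchy--Schwarz inequality yields
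\[
\|\lambda_t^\mu\|\le2\Big\|\sum_s\mu(s)p_s\Big\|^{1/2}\le2\delta^{1/2}.
\]
This proves (iii).
\end{proof}

Now let $X$ be a compact $\g$-space. We compare $W_F$ with two open subsets of $X$.
The first is
\[
\bW_F=\{x\in X:\g_y\cap F\ne\emptyset\text{ for all }y\in q^{-1}(x)\}.
\]
It is open because its complement is the image of the clopen set $\{y:\g_y\cap F=\emptyset\}$.
The second, denoted by $V_F$, is the union of all open sets $V\subset X$ such that
\begin{itemize}
\item $F\cap\g_x=F\cap\g_{(V)}$ for all $x\in V$, and
\item $F$ is not confining for $\g_{(V)}$.
\end{itemize}
By Lemma \ref{lemconf} (iv), these two conditions pass to non-empty open subsets of $V$.

\begin{prop}\label{propkey}
The following statements hold.
\begin{enumerate}
\item The interior of $W_F$ equals $\bW_F$.
\item The set $V_F$ is disjoint from $W_F$, and $V_F\cup\bW_F$ is dense in $X$.
\end{enumerate}
In particular, $W_F\setminus\bW_F$ is nowhere dense.
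\end{prop}
\begin{proof}
Let $(H_x)_{x\in X}$ be a family of subgroups with $H_x\le\g_x$ and $H_{gx}=gH_xg^{-1}$; no continuity is assumed.
We claim that if $U$ is open and $F$ is confining for $H_x$ for all $x\in U$, then $U\subset\bW_F$.

Let $Y$ be the closure in $\cS_a(X,\g)$ of
\[
\{(x,\Lambda):x\in X,\ \Lambda\in\cA(H_x)\}.
\]
It projects onto $X$, and it is invariant by \eqref{eqcan}.
By Lemma \ref{lemconf}, all members of $\cA(H_x)$ meet $F$ when $x\in U$.
Thus the open set $\{(x,\Lambda):x\in U,\ \Lambda\cap F=\emptyset\}$ is disjoint from $Y$.
For $y\in q^{-1}(U)$, Lemma \ref{lemdom} provides $\Lambda\le\g_y$ with $(q(y),\Lambda)\in Y$.
So $\g_y$ meets $F$, and the claim follows.

The claim with $H_x=\g_x$ shows that the interior of $W_F$ lies in $\bW_F$.
Conversely, let $x\in\bW_F$ and $y\in q^{-1}(x)$.
Then $\g_y$ is an amenable subgroup of $\g_x$.
For $s\in\g_x$ the group $s\g_ys^{-1}=\g_{sy}$ meets $F$, since $q(sy)=x$.
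Hence the open set $\bW_F$ lies in $W_F$, and (i) is proved.

Suppose that $x$ belongs to a set $V$ as in the definition of $V_F$.
A measure which satisfies Lemma \ref{lemconf} (iv) for $\g_{(V)}$ also satisfies it for $\g_x$, so $x\notin W_F$.

Finally, let $U$ be a non-empty open set disjoint from $\bW_F$.
By the claim with $H_x=\g_x^\circ$, there is $x\in U\cap O_F$ such that $F$ is not confining for $\g_x^\circ$.
Take $\mu\in P(\g_x^\circ)$ as in Lemma \ref{lemconf} (iv).
Choose an open neighborhood $V$ of $x$ which is fixed pointwise by the support of $\mu$ and on which $x'\mapsto F\cap\g_{x'}$ is constant.
Then $\mu\in P(\g_{(V)})$ and $F\cap\g_{(V)}=F\cap\g_x^\circ$.
Therefore $x\in V_F$, which completes the proof of (ii).
\end{proof}

\section{Characterizations of the intersection property}\label{main}

\begin{proof}[Proof of Theorem \ref{thmC}]
Condition (iii) contains both (i) and (ii).

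Assume (i) or (ii). In either case $\pi$ is faithful on $D_X$.
The $\g$-morphism $\pi(a)\mapsto E(a)$ on $\pi(D_X)$ extends to a $\g$-morphism $\phi\colon\pi(\cross{\bX})\to C(\bX)$.
Let $t\in\g_x^\circ\setminus\{e\}$.
By \eqref{eqcomm} there is $h\in C(X)$ with $h(x)=1$ and $h\lambda_t\in D_X$.
Lemma \ref{lemexp} gives
\[
h\chi_t=\phi(\pi(h\lambda_t))=E(h\lambda_t)=0,
\]
so $t$ has no fixed point in $q^{-1}(x)$.
It follows that the open set $\bW_F$ is disjoint from the dense set $O_F$, hence empty.
Now (iv) follows from Proposition \ref{propkey} (i).

Assume (iv). By Proposition \ref{propkey}, $V_F$ is dense for every $F$.
So every non-empty open set $U$ contains a non-empty open set $V$ for which $F$ is not confining for $\g_{(V)}$. This gives (v).

Assume (v). Let $B$ be as in (iii), and suppose that $J$ is a non-zero ideal of $B$ with $J\cap C(X)=0$.
Then $\mathrm{dist}(f,J)=\|f\|$ for $f\in C(X)$.
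Take a positive $a\in J$ with $\|E(a)\|=1$.
Choose a finite set $F\subset\g\setminus\{e\}$ and functions $f_t\in C(X)$ such that
\[
a_0=E(a)+\sum_{t\in F}f_t\lambda_t
\]
satisfies $\|a-a_0\|<1/4$.
By shrinking $\{x:E(a)(x)>1/2\}$ finitely many times, we find a non-empty open subset $U$ of it such that each $t\in F$ either lies in $\g_{(U)}$ or satisfies $tU\cap U=\emptyset$.
Put $F_0=F\cap\g_{(U)}$.
By (v) and Lemma \ref{lemconf}, there are a non-empty open $V\subset U$ and $\mu\in P(\g_{(V)})$ with
\[
\sum_{t\in F_0}\|f_t\|\,\|\lambda_t^\mu\|<1/4 .
\]

Let $h\in C(X)$ be a positive function of norm one vanishing outside $V$.
For $s\in\g_{(V)}$, the contraction $z_s=h\lambda_s$ lies in $D_X\subset B$.
Hence $b=\sum_s\mu(s)z_s^*az_s$ belongs to $J$.
We have $hf_t\lambda_th=0$ for $t\in F\setminus F_0$, and \eqref{eqcomm} gives
\[
\sum_s\mu(s)z_s^*a_0z_s=h^2E(a)+\sum_{t\in F_0}h^2f_t\lambda_t^\mu .
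\]
Consequently $\|b-h^2E(a)\|<1/2<\|h^2E(a)\|$, a contradiction. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The points whose stabilizer is not $\Cst$-simple form the countable union $\bigcup_FW_F$.
If (i) holds, each $W_F$ is nowhere dense by Theorem \ref{thmC} and Proposition \ref{propkey}, so (iii) holds.
Baire's theorem shows that (iii) implies (ii).
If (ii) holds, each $W_F$ has empty interior, and Theorem \ref{thmC} gives (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Stabilizers do not change on passing to an invariant subset, and a closed invariant set is a union of orbit closures.
So (i) and (ii) are equivalent by Theorem \ref{thmA}.
Condition (iii) implies (ii), because the stabilizers along an orbit are isomorphic.
If $X$ is metrizable, the points with dense orbit in $Z=\overline{\g x}$ form a dense $G_\delta$ subset of $Z$.
Under (i), this set meets the comeager subset of $Z$ given by Theorem \ref{thmA}, which proves (iii).
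\end{proof}

We also recover Theorem \ref{thmkaw} for arbitrary groups, with only one subgroup to be tested at each point.

\begin{cor}
For any discrete group $\g$, the two conditions in Theorem \ref{thmkaw} are equivalent.
Moreover, it suffices to check the second one for a single $\Lambda\in\cA(\g_x)$ at each $x\in X$.
\end{cor}
\begin{proof}
Assume the first condition.
Fix $(x,\Lambda)\in\cS_a(X,\g)$, an open neighborhood $U$ of $x$ and a finite $F\subset\g\setminus\{e\}$.
By Theorem \ref{thmC} and Proposition \ref{propkey}, the set $W_F\cap\overline{\g x}$ is nowhere dense in $\overline{\g x}$.
So $gx\in U\setminus W_F$ for some $g$.
Then some $s\in\g_{gx}$ satisfies $sg\Lambda(sg)^{-1}\cap F=\emptyset$, while $sgx=gx\in U$.
Letting $U$ and $F$ vary produces the required net.

Conversely, suppose that each $x$ admits such a net $(g_i)$ for one $\Lambda\in\cA(\g_x)$.
For a given $F$, eventually $g_ix\notin W_F$, by \eqref{eqcan} and Lemma \ref{lemconf}.
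Thus $Z\setminus W_F$ is dense in every closed invariant set $Z$, and Theorem \ref{thmC} applies.
\end{proof}

Since $X$ need not be metrizable, Theorem \ref{thmC} has a measure theoretic consequence.

\begin{cor}
Let a countable group $\g$ act non-singularly on a standard probability space $\Omega$.
Then $L^\infty(\Omega)$ detects the ideals of the $\Cst$-algebra $L^\infty(\Omega)\rtimes_r\g$ if and only if $\g_\omega$ is $\Cst$-simple for almost every $\omega\in\Omega$.
\end{cor}
\begin{proof}
Write $L^\infty(\Omega)=C(X)$.
The non-empty clopen sets form a basis of $X$ and correspond to the sets of positive measure, modulo null sets.
As $\Omega$ is standard, an element of $\g$ fixes a clopen set pointwise exactly when it fixes almost every point of the corresponding measurable set.
So Theorem \ref{thmC} (v) can be read with sets of positive measure in place of open sets.

In Lemma \ref{lemconf} (iv) we may restrict to the countably many $\mu$ with rational values.
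In particular, $\Omega_F=\{\omega:F\text{ is confining for }\g_\omega\}$ is measurable.
If $\Omega_F$ has positive measure, choose $U\subset\Omega_F$ of positive measure on which $F\cap\g_\omega$ is a constant set $F_0$.
Then (v) fails for $U$ and $F_0$.
Conversely, suppose that all $\Omega_F$ are null, and let $U$ and $F$ be as in (v).
One rational $\mu$ satisfies Lemma \ref{lemconf} (iv) for $\g_\omega$ for all $\omega$ in a set $V\subset U$ of positive measure.
Then $F$ is not confining for $\g_{(V)}$.
\end{proof}

\section{Generic fibers and amenable URS's}\label{fib}
In this section and the next, $\g$ is countable.
For $x\in X$, put
\[
\cY_x=\{\g_y:y\in q^{-1}(x)\}.
\]
By Proposition \ref{propenv}, this is a non-empty closed $\g_x$-invariant set of amenable subgroups of $\g_x$.
Let $X_1$ be the set of points $x$ which satisfy $\g_x=\g_x^\circ$ and lie in none of the sets $W_F\setminus\bW_F$.
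It is invariant, and it is comeager by Proposition \ref{propkey}.

\begin{lem}\label{lemfib}
For $x\in X_1$, the only minimal closed $\g_x$-invariant subset of $\cY_x$ is $\cA(\g_x)$.
\end{lem}
\begin{proof}
By Lemma \ref{lemmin}, it is enough to show that each $K\in\cY_x$ contains a member of $\cA(\g_x)$.
Otherwise each member of $\cA(\g_x)$ has an element outside $K$.
By compactness, a finite set $F\subset\g\setminus K$ meets all members of $\cA(\g_x)$.
Then $x\in W_F$, and hence $x\in\bW_F$.
This contradicts $K\cap F=\emptyset$.
\end{proof}

It remains to see that $\cY_x$ is itself minimal for generic $x$.

\begin{proof}[Proof of Theorem \ref{thmD}]
The set
\[
Z=\{y\in q^{-1}(X_1):\g_y\in\cA(\g_{q(y)})\}
\]
is invariant by \eqref{eqcan}, and $q(Z)=X_1$ by Lemma \ref{lemfib}.
So $Z$ is dense in $\bX$ by Proposition \ref{propenv} (iii).

Fix a clopen set $C\subset\Sub(\g)$, and let $\tilde C=\{y\in\bX:\g_y\in C\}$, which is clopen.
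Define
\[
G_C=\{x\in X:q^{-1}(x)\subset S\tilde C\text{ for some finite }S\subset\g_x^\circ\}.
\]
For fixed $S$, both conditions on $x$ are open, so $G_C$ is open.
We claim that for $x\in X_1$,
\begin{equation}\label{eqGC}
x\in G_C\iff\cA(\g_x)\cap C\ne\emptyset .
\end{equation}
Since $\g_x=\g_x^\circ$ and $q^{-1}(x)$ is compact, the left side says that every member of $\cY_x$ has a $\g_x$-conjugate in $C$.
The members with no such conjugate form a closed invariant subset of $\cY_x$.
By Lemma \ref{lemfib}, this subset is non-empty if and only if it contains $\cA(\g_x)$, that is, if and only if $\cA(\g_x)\cap C=\emptyset$.
This proves \eqref{eqGC}.

The closed set $N_C=q(\tilde C)\setminus G_C$ has empty interior.
Indeed, if $U\subset q(\tilde C)$ is non-empty and open, then the non-empty open set $q^{-1}(U)\cap\tilde C$ contains a point $y\in Z$.
By \eqref{eqGC}, $q(y)\in U\cap G_C$.

There are only countably many clopen sets $C$, so $X_1\setminus\bigcup_CN_C$ is comeager.
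For $x$ in this set, \eqref{eqGC} shows that every clopen set meeting $\cY_x$ also meets its closed subset $\cA(\g_x)$.
Therefore $\cY_x=\cA(\g_x)$.
\end{proof}

If $X$ is minimal, so is $\bX$, and $\cA_X=\{\g_y:y\in\bX\}$ is a URS of $\g$.
By \cite[Theorem 7.4]{kawabe}, it is the largest amenable URS dominated by the stabilizer URS of $X$.

\begin{cor}
Let $X$ be minimal, $x\in X_{\mathrm{gen}}$ and $\Lambda\in\cA(\g_x)$. Then
\[
\cA_X=\overline{\{g\Lambda g^{-1}:g\in\g\}}.
\]
\end{cor}
\begin{proof}
The subgroup $\Lambda$ lies in $\cY_x\subset\cA_X$, and $\cA_X$ is minimal.
\end{proof}

\section{The ideal arising from generic stabilizers}\label{maxid}
For minimal $X$, Kawabe constructed a simple quotient of $\cross{X}$ from a point of $\bX$ \cite[Theorem 8.1]{kawabe}.
Combining his argument with Theorem \ref{thmD}, we treat arbitrary $X$ and express the quotient through the Furstenberg URS's of the groups $\g_x$.

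\begin{thm}\label{thmideal}
Let $S\subset X_{\mathrm{gen}}$ be a set such that $\g S$ is dense in $X$, and choose $\Lambda_x\in\cA(\g_x)$ for each $x\in S$. The ideal
\[
I_X=\bigcap_{x\in S}\ker\pi_{x,\Lambda_x}
\]
of $\cross{X}$ is independent of these choices, and it is maximal among the ideals having zero intersection with $C(X)$.
\end{thm}
\begin{proof}
For $y\in\bX$, let $\omega_y$ be the state $f\lambda_t\mapsto f(y)\chi_t(y)$ on $\cross{\bX}$.
The map $y\mapsto\omega_y$ is weak$^*$ continuous, and
\[
\|\pi_{y,\g_y}(a)\delta_{g\g_y}\|^2=\omega_{gy}(a^*a).
\]
For $x\in S$, pick $y_x\in q^{-1}(x)$ with $\g_{y_x}=\Lambda_x$.
Then $\pi_{x,\Lambda_x}$ is the restriction of $\pi_{y_x,\Lambda_x}$.
The union of the orbits $\g y_x$ is dense in $\bX$ by Proposition \ref{propenv} (iii). Hence
\[
I_X=\{a\in\cross{X}:\omega_y(a^*a)=0\text{ for all }y\in\bX\}.
\]
This is the kernel of $\pi$ on $\cross{X}$.
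So $I_X$ is independent of the choices, and $I_X\cap C(X)=0$.

Let $J\supset I_X$ be an ideal with $J\cap C(X)=0$.
By injectivity, there is a $\g$-morphism $(\cross{X})/J\to C(\bX)$ which is the identity on $C(X)$.
Compose it with the quotient map from $\pi(\cross{X})$, and extend the result to a $\g$-morphism $\phi\colon\pi(\cross{\bX})\to C(\bX)$.
Then $\phi\circ\pi$ vanishes on $J$, and $\mathrm{ev}_y\circ\phi\circ\pi=\omega_y$ by Lemma \ref{lemexp}.
Thus $J\subset I_X$.
\end{proof}

In particular, $X$ has the intersection property if and only if $I_X=0$.
If $X$ is minimal, then $\pi_{x,\Lambda}(\cross{X})$ is simple for all $x\in X_{\mathrm{gen}}$ and $\Lambda\in\cA(\g_x)$.

\section{Examples}\label{exs}
The first example shows that Theorem \ref{thmA} has no analogue for uncountable groups, with either $\g_x$ or $\g_x^\circ$.

\begin{exam}\label{exunc}
Let $I$ be a non-empty discrete set, $I^+=I\cup\{\infty\}$ its one-point compactification, and $T=(I^+)^{\IN}$.
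Let $G$ be the free group on $a,b_1,b_2,\dots$, and put $\g=\bigoplus_{i\in I}G$.
For $\xi\in T$, define
\[
H_\xi=\bigoplus_{i\in I}H_{\xi,i},\qquad H_{\xi,i}=\langle a,\ b_n:\xi_n=i\rangle .
\]
Whether a given $g\in\g$ lies in $H_\xi$ depends on finitely many clopen conditions $\xi_n=i$.
So $\xi\mapsto H_\xi$ is continuous.
Let $X$ be the closure of
\[
X_0=\{(gH_\xi,\xi):g\in\g,\ \xi\in T\}\subset\{0,1\}^\g\times T,
\]
with $\g$ acting by left translation on the first coordinate.
The set $T_g=\{(gH_\xi,\xi):\xi\in T\}$ is homeomorphic to $T$.
It is compact and dense in the clopen set $\{(C,\xi)\in X:g\in C\}$, so the two sets are equal.
Thus $X_0$ is open and dense in $X$.
For $x=(gH_\xi,\xi)$ we have $\g_x=gH_\xi g^{-1}$, and continuity gives $\g_x=\g_x^\circ$.

We check that $X$ has the intersection property.
Fix $g\in\g$ and a finite set $F\subset\g\setminus\{e\}$, supported on a finite set $I_0\subset I$ of coordinates.
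The sequences $\xi$ in which every $i\in I_0$ occurs are dense in $T$.
For such $\xi$, the set $g^{-1}Fg\cap H_\xi$ lies in $\bigoplus_{i\in I_0}H_{\xi,i}$.
This group is a finite product of non-abelian free groups, so it is $\Cst$-simple.
By Lemma \ref{lemconf} (iv), $g^{-1}Fg$ is not confining for $H_\xi$.
Hence $X\setminus W_F$ is dense, and Theorem \ref{thmC} applies.

If $I$ is uncountable, every $\xi$ omits some $i$, and $H_\xi$ has the central subgroup $H_{\xi,i}\cong\IZ$.
So no point of the dense open set $X_0$ has a $\Cst$-simple stabilizer.

If $I$ is a singleton, then $\g$ is countable and $X$ is metrizable.
The points of $X_0$ over $\xi=(\infty,\infty,\dots)$ satisfy $\g_x=\g_x^\circ\cong\IZ$.
So the comeager set in Theorem \ref{thmA} need not contain all continuity points of the stabilizer map.
\end{exam}

This space is not minimal. We do not know whether a minimal action of an uncountable group with simple crossed product must have a point $x$ for which $\g_x^\circ$ is $\Cst$-simple.

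The second example shows that metrizability is needed in Theorem \ref{thmB} (iii), even for a virtually abelian group.

\begin{exam}\label{exmet}
Let $\cU$ be a free ultrafilter on $\IN$ and $L=\bigoplus_{\IN}\IZ/3\IZ$.
The subgroups $L_S=\bigoplus_{S}\IZ/3\IZ$, $S\in\cU$, form a neighborhood basis at $0$ for a non-discrete Hausdorff group topology on $L$.
Let $X\supset L$ be the Stone space of the Boolean algebra of clopen subsets of $L$; we regard its points as ultrafilters of clopen sets.
The affine action of $\g=L\rtimes\{\pm1\}$ on $L$ extends to $X$.
The set $L$ is a dense orbit, and its stabilizers have order two.

The action on $X\setminus L$ is free.
Indeed, a non-zero translation cyclically permutes the three clopen sets defined by a suitable coordinate, so it has no fixed point.
All elements of $\g\setminus L$ are conjugate to $r\colon v\mapsto-v$.
A point $y\neq0$ of $X$ contains $L\setminus L_S$ for some $S\in\cU$.
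Since $r$ fixes no non-trivial coset of $L_S$, we can write $L\setminus L_S=C\sqcup rC$ with $C$ a union of cosets.
Hence $ry\ne y$.

As $X$ has no isolated points and $L$ is countable, $X\setminus L$ is dense.
Proper closed invariant sets are disjoint from $L$.
Thus conditions (i) and (ii) of Theorem \ref{thmB} hold.

Now suppose that $y\in X$ has a dense orbit.
Then $y$ contains a coset $v_S+L_S$ for every $S\in\cU$.
These cosets meet pairwise, so the restrictions of the $v_S$ to $\IN\setminus S$ fit together to a function $v\colon\IN\to\IZ/3\IZ$.
The support of $v$ has finite intersection with every set not in $\cU$.
Every infinite set has an infinite subset not in $\cU$, so the support is finite.
Hence $v\in L$ and $y=v$.
Therefore no point with dense orbit has a $\Cst$-simple stabilizer, and (iii) fails.
\end{exam}

\end{document}
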